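\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\si}{\sigma}
\newcommand{\lb}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Convergent short-distance expansions for the critical Ising model in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scaling limit of the two-dimensional Ising model at the critical temperature in a magnetic field. We prove that every spin correlation function is, at short distances, the sum of a convergent series in fractional powers and logarithms of the distance. This series is the one produced by conformal perturbation theory. Its sum extends analytically to the whole Riemann surface of the logarithm, and therefore determines the crossover from critical to massive behavior at all distances. For the thermal perturbation, properties of this kind come from Toeplitz determinants and Painlev\'e equations. In a field we use instead a linear problem in Hilbert space with a regular singular point. The main step is to show that its monodromy is a bounded operator.
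\end{abstract}

\section{Introduction}

Consider the nearest-neighbor Ising model on the lattice $\delta\mathbb Z^2$, with spins $s_x=\pm1$ and weight
\be\label{weight}
\exp\Big(\frac1T\sum_{x\sim y}s_xs_y+H\sum_xs_x\Big).
\ee
At the critical point $T=T_c$, $H=0$, the two-spin correlation decays like the distance to the power $-1/4$. Close to this point it crosses over to a different behavior at the scale of the correlation length. We are interested in the function which describes the crossover.

For $H=0$ this function is well understood. The diagonal correlation is a Toeplitz determinant whose symbol develops a Fisher--Hartwig singularity as $T\to T_c$. Wu, McCoy, Tracy and Barouch \cite{WMTB} expressed the scaling function through a Painlev\'e transcendent. Claeys, Its and Krasovsky \cite{CIK} obtained the transition uniformly, as a case of a general theorem relating emerging singularities to Painlev\'e~V. The link with Painlev\'e equations gives much more than leading asymptotics. A Painlev\'e V tau function is holomorphic on the universal cover of $\mathbb C\setminus\{0\}$. Its behavior at $0$ is governed by monodromy data \cite{J}, and for generic data it is given by a convergent series there \cite{GIL,LNR}.

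The critical point can also be left in the direction of $H$. No Toeplitz determinant or differential equation for the correlations is then known; see \cite{MM} for a survey of the difficulties. In this paper we show that the magnetic scaling functions nevertheless have both properties just mentioned. They are holomorphic on the universal cover, and they are sums of convergent series at the origin.

\subsection{Background: the model in a magnetic field}

From now on $T=T_c$. Set
\[
\lb=\tfrac{15}8,\qquad \si^\delta(z)=\kappa\,\delta^{-1/8}s_{[z]},\qquad z\in\mathbb C,
\]
where $[z]$ is the site closest to $z$. The constant $\kappa$ is chosen so that $\E_0[\si^\delta(0)\si^\delta(z)]\to|z|^{-1/4}$ as $\delta\to0$, where $\E_0$ is the infinite-volume expectation at $H=0$. For $h>0$ and distinct points $z=(z_1,\dots,z_n)$, let
\be\label{defG}
G_h(z)=\lim_{\delta\to0}\E\big[\si^\delta(z_1)\cdots\si^\delta(z_n)\big],\qquad H=\kappa h\delta^{\lb},
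\ee
the expectation being taken in infinite volume. The corresponding random field was constructed by Camia, Garban and Newman \cite{CGN}. Its correlation length is of order $h^{-8/15}$ \cite{CJN}. We check in Section \ref{sec:limit} that the limit (\ref{defG}) exists and that
\be\label{defF}
r^{n/8}G_h(rz)=F_z(x),\qquad x=h^{8/15}r,
\ee
for a function $F_z$ independent of $h$. This is the scaling function.

In the physics literature, $F_z$ is computed for large $x$ from the $E_8$ scattering theory \cite{Z1,DM}. For small $x$ it is computed by conformal perturbation theory. This method was introduced in its present form by Al.~Zamolodchikov \cite{Z2}, formulated to all orders by Guida and Magnoli \cite{GM1}, and applied to our model in \cite{GM2,CGM}. It gives a series in fractional powers and logarithms of $x$, whose coefficients are finite parts of infrared divergent integrals multiplied by one-point functions. Low orders have been compared with numerical data, but we know of no proof that the series converges. The closest rigorous results concern other questions: the operator product expansion at a fixed order of perturbation theory \cite{HK}, or perturbation series with a cutoff in space-time \cite{BR,BFR}. The latter converge because of a factor $1/k!$ at order $k$. It is not clear what survives of this factor once finite parts are taken.

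\subsection{Statement of results}

\begin{theorem}\label{thm:main}
There is a constant $x_0>0$ such that the following holds for every $n\ge1$ and all distinct $z_1,\dots,z_n$.
\begin{itemize}
\item[(i)] The function $\tau\mapsto F_z(e^\tau)$ extends to an entire function.
\item[(ii)] There are polynomials $P_j$, depending on $z$, with $\deg P_j\le j/15$, such that
\be\label{series}
F_z(x)=\sum_{j=0}^\infty x^{j/8}P_j(\ln x),\qquad |x|\max_i|z_i|<x_0,
\ee
on the Riemann surface of the logarithm. The series converges absolutely and locally uniformly, even if each $P_j$ is split into monomials.
\item[(iii)] $P_0$ is the critical correlation (\ref{crit}). If $n$ is even, then $P_j=0$ unless $j/8\in\mathbb Z_{\ge0}+\frac{15}4\mathbb Z_{\ge0}$.
\end{itemize}
\end{theorem}

In particular, the two-spin correlation satisfies
\[
G_h(0,r)=r^{-1/4}\sum_{m,k\ge0}x^{m+15k/4}\,p_{mk}(\ln x),\qquad x=h^{8/15}r<x_0,
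\]
with polynomials $p_{mk}$ and $p_{00}=1$. By (i), this series determines it for all $r$.

To identify the coefficients we need the critical theory in radial quantization, which is recalled in Section \ref{sec:field}. It consists of a Hilbert space $\HH$, a vacuum vector $\Om$, a dilation generator $D\ge0$ with spectrum in $\frac18\mathbb Z$, and the spin field $\si(z)$. Products of fields are ordered by modulus. Let $(e_\nu)$ be an orthonormal basis with $De_\nu=\Delta_\nu e_\nu$ and $e_0=\Om$. For distinct nonzero $z_i$, put
\be\label{defI}
I_{\nu,k}(z;R)=\frac1{k!}\int_{|w_1|,\dots,|w_k|<R}
\la e_\nu,\si(w_1)\cdots\si(w_k)\si(z_1)\cdots\si(z_n)\Om\ra\,d^2w .
\ee

\begin{theorem}\label{thm:cpt}
As $R\to\infty$, $I_{\nu,k}(z;R)$ has an expansion in the functions $R^{j/8}\ln^lR$, $j\in\mathbb Z$, $l\ge0$. Let $C_{\nu,k}(z)$ be its constant term. There are polynomials $Q_\nu$, independent of $n$, $z$ and $h$, with $Q_0=1$, such that
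\be\label{cpt}
G_h(z)=\sum_{\nu}\sum_{k=0}^\infty h^{8\Delta_\nu/15}Q_\nu(\ln h)\;h^kC_{\nu,k}(z),\qquad h^{8/15}\max_i|z_i|<x_0 .
\ee
The double series converges absolutely. The finitely many terms with $\Delta_\nu+\lb k=j/8$ make up the $j$-th term of (\ref{series}).
\end{theorem}

Formula (\ref{cpt}) is the expansion of conformal perturbation theory. The $C_{\nu,k}$ are the perturbative Wilson coefficients, and the factors $h^{8\Delta_\nu/15}Q_\nu(\ln h)$ play the role of the one-point functions. The proof does not use integrability.

\begin{remark}
We do not evaluate $x_0$ or the polynomials $Q_\nu$, and we do not claim that (\ref{series}) converges for all $x$. We also do not treat a simultaneous perturbation of the temperature. Our argument would need a lattice scaling limit with a non-constant mass (see the discussion in \cite{PVW}), and a version of Proposition \ref{prop:ineq} with energy insertions.
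\end{remark}

\subsection{The transfer operator and its monodromy}

The role of the linear system in the theory of Painlev\'e equations is taken here by the transfer operator of an annulus. For $R=e^\tau>1$ it is
\be\label{defU}
U(\tau;h)=R^{-D}\sum_{k=0}^\infty\frac{h^k}{k!}\int_{1<|w_j|<R}\si(w_1)\cdots\si(w_k)\,d^2w .
\ee
Formally, $\partial_\tau U=(-D+he^{\lb\tau}V)U$ with $V=\int_0^{2\pi}\si(e^{i\theta})d\theta$. In the variable $e^{\tau/8}$ this equation has a Fuchsian singularity at the origin, but its coefficients are unbounded. We prove that it has a convergent normal form all the same. Let $\Pi_E$ be the projection onto $\ker(D-E)$.

\begin{theorem}\label{thm:U}
\begin{itemize}
\item[(i)] $U(\tau;h)$ extends to a bounded operator for all $h\in\mathbb C$ and $\Re\tau\ge0$. It is entire in $h$, holomorphic for $\Re\tau>0$, and weakly continuous for $\Re\tau\ge0$. It satisfies
\be\label{comp}
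U(\tau+\tau';h)=U(\tau';he^{\lb\tau})\,U(\tau;h).
\ee
\item[(ii)] There are $h_0>0$ and holomorphic functions $S(h)=1+\sum_{k\ge1}S_kh^k$ and $N(h)=\sum_{k\ge1}N_kh^k$ on $|h|<h_0$, with values in the bounded operators and with $S(h)$ invertible, such that
\be\label{normal}
U(\tau;h)=S(he^{\lb\tau})\,e^{-\tau D}e^{\tau N(h)}S(h)^{-1},\qquad \Re\tau\ge0,\quad |he^{\lb\tau}|<h_0 .
\ee
Moreover, for all $k\ge1$ and all $E$,
\be\label{reson}
N_k\Pi_E=\Pi_{E-\lb k}N_k\Pi_E,\qquad \Pi_{E-\lb k}S_k\Pi_E=0 .
\ee
\end{itemize}
\end{theorem}

The main point is that (i) includes imaginary $\tau$, where $e^{-\tau D}$ gives no damping. In particular the monodromy $U(16\pi i;h)$ is bounded. This follows from an inequality for products of vertex operators whose constant does not depend on the energy of the states.

That a single smeared vertex operator of small charge is bounded is known; Rehren \cite{Reh} proves it by comparison with a free fermion. Constantinescu and Scharf \cite{CS} suggested using such bounds in conformal perturbation theory. Time-ordered products are not products of smeared operators, and for them we need to integrate the \emph{absolute value} of a matrix element. We do so by writing its fourth power as a nonnegative fermionic correlation.

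\subsubsection*{Outline of the paper}
The inequality is proved in Section \ref{sec:ineq}. In Section \ref{sec:field} we transfer it to the spin field by bosonization. Theorem \ref{thm:U} is proved in Section \ref{sec:U}. In Section \ref{sec:limit} we write $G_h$ as a scalar product in $\HH$. Theorems \ref{thm:main} and \ref{thm:cpt} are deduced in Section \ref{sec:final}.

Scalar products are linear in the second argument. The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{An inequality for products of vertex operators}\label{sec:ineq}

Let $\BB$ be the Fock space of the oscillators $a_n$, $n\ne0$, with $[a_m,a_n]=m\delta_{m,-n}$ and $a_n^*=a_{-n}$. Here and in the other graded spaces below, a vector is called \emph{finite} if it has finitely many homogeneous components. For $q\in\mathbb R^k$ and $\zeta\in(\mathbb C\setminus\{0\})^k$, let
\[
\Gamma_q(\zeta)=\exp\Big(\sum_{n\ge1}\frac{a_{-n}}n\sum_jq_j\zeta_j^n\Big)
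\exp\Big(-\sum_{n\ge1}\frac{a_n}n\sum_jq_j\zeta_j^{-n}\Big).
\]
Its matrix elements between finite vectors are Laurent polynomials in $\zeta$.

Let $\FF=\ell^2(\frac12\mathbb Z)\otimes\BB$. Write $|p\ra$ for the vacuum of charge $a_0=p$, and $\mathsf T_q$ for the shift $p\mapsto p+q$. The vertex operators are $V_q(\zeta)=\mathsf T_q\zeta^{qa_0}\Gamma_q(\zeta)$, $q\in\frac12\mathbb Z$. We use the following standard facts \cite{Kac}. First,
\be\label{wick}
V_{q_k}(\zeta_k)\cdots V_{q_1}(\zeta_1)=\prod_{i<j}(\zeta_j-\zeta_i)^{q_iq_j}\;
\mathsf T_{q_1+\dots+q_k}\prod_j\zeta_j^{q_ja_0}\;\Gamma_q(\zeta),
\ee
expanded in powers of $\zeta_i/\zeta_j$, $i<j$. Second, on integer charges the modes of $V_{\pm1}$ satisfy the canonical anticommutation relations. Hence
\be\label{car}
\Big\|\int_{\mathbb T}f(\zeta)V_{\pm1}(\zeta)\,dm(\zeta)\Big\|\le\|f\|_{L^2(m)},
\ee
where $m$ denotes normalized Haar measure on the unit circle $\mathbb T$ or on a power of it.

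\begin{proposition}\label{prop:ineq}
Let $\mu\in\{\pm1\}^k$, and let $\xi,\eta\in\BB\otimes\BB$ be finite vectors. For $(\zeta,\zeta')\in\mathbb T^{2k}$ set
\[
\gamma_\mu(\zeta,\zeta')=\prod_{i<j}\big|(\zeta_i-\zeta_j)(\zeta'_i-\zeta'_j)\big|^{\mu_i\mu_j/4}\,
\big|\la\xi,\Gamma_{\mu/2}(\zeta)\otimes\Gamma_{\mu/2}(\zeta')\,\eta\ra\big| .
\]
Then
\be\label{ineq}
\int_{\mathbb T^{2k}}\gamma_\mu\,dm\le144^k(k!)^{1/4}\|\xi\|\,\|\eta\| .
\ee
\end{proposition}

\begin{proof}
We may assume that $\|\xi\|=\|\eta\|=1$.

\emph{Step 1: the fourth power.} Let $\iota$ be the unitary involution which changes the sign of all oscillators. For $\zeta\in\mathbb T^k$ we have $\Gamma_q(\zeta)^*=\Gamma_{-q}(\zeta)=\iota\Gamma_q(\zeta)\iota$. With $A=\Gamma_{\mu/2}(\zeta)\otimes\Gamma_{\mu/2}(\zeta')$, this gives $\overline{\la\xi,A\eta\ra}=\la\iota\eta,A\iota\xi\ra$. Therefore
\[
|\la\xi,A\eta\ra|^4=\la\hat\xi,A^{\otimes4}\hat\eta\ra,\qquad
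\hat\xi=\xi\otimes\xi\otimes\iota\eta\otimes\iota\eta,\quad
\hat\eta=\eta\otimes\eta\otimes\iota\xi\otimes\iota\xi .
\]
Make an orthogonal change of the four families of oscillators in $\BB^{\otimes4}$, with first new family $\frac12(a_n^{(1)}+\dots+a_n^{(4)})$. This unitary map takes $\Gamma_{\mu/2}(\zeta)^{\otimes4}$ to $\Gamma_\mu(\zeta)\otimes1$. Doing the same for $\zeta'$, we obtain
\be\label{fourth}
\gamma_\mu^4=\prod_{i<j}\big|(\zeta_i-\zeta_j)(\zeta'_i-\zeta'_j)\big|^{\mu_i\mu_j}\,
\la\hat\xi,\Gamma_\mu(\zeta)\otimes\Gamma_\mu(\zeta')\otimes1\,\hat\eta\ra,
\ee
where $\hat\xi,\hat\eta$ are finite unit vectors independent of $\zeta,\zeta'$.

\emph{Step 2: a box.} Write $\zeta_j=e^{2\pi iu_j}$ with $u_j\in[0,1)$. A \emph{box} is a product $b=I_1\times\dots\times I_k$ of pairwise disjoint intervals of $[0,1)$. We have
\[
\zeta_j-\zeta_i=2ie^{\pi i(u_i+u_j)}\sin\pi(u_j-u_i),
\]
and the sine has constant sign on $b$. So on $b$ the product $\prod|\zeta_i-\zeta_j|^{\mu_i\mu_j}$ equals $\prod(\zeta_j-\zeta_i)^{\mu_i\mu_j}$ times $\prod_j\omega_j(u_j)$, with smooth functions $\omega_j$ of modulus one.

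Let $b,b'$ be boxes. Let $0\le\chi_j,\chi_j'\le1$ be smooth functions supported in the interiors of their sides. Multiply (\ref{fourth}) by $\prod\chi_j(u_j)\chi'_j(u'_j)$ and integrate. By (\ref{wick}), the result is a matrix element between unit vectors of a product of $2k$ fermions $V_{\pm1}$, smeared with $\chi_j\omega_j$ and $\chi'_j\omega'_j$. (The supports avoid the diagonals, so the expansion in (\ref{wick}) agrees there, as a distribution, with the function it expands.) Apply (\ref{car}), and let $\chi_j,\chi'_j$ increase to $1$. We find
\[
\int_{b\times b'}\gamma_\mu^4\,dm\le(|b||b'|)^{1/2}.
\]
By H\"older's inequality,
\be\label{box}
\int_{b\times b'}\gamma_\mu\,dm\le(|b||b'|)^{7/8}.
\ee

\emph{Step 3: the sum over boxes.} Given distinct $u_1,\dots,u_k$, let $I_j$ be the largest dyadic interval containing $u_j$ and no other $u_i$. The $I_j$ are disjoint, and every point of $I_1\times\dots\times I_k$ produces the same intervals. These boxes therefore partition $[0,1)^k$ up to a null set. Let $\mathcal Z_k=\sum_b|b|^{7/8}$, so that $\mathcal Z_1=1$.

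For $k\ge2$, sum first over the smallest dyadic interval containing all the points. If it has length $2^{-l}$, there are $2^l$ choices for it, and both of its halves are occupied. Hence
\[
\mathcal Z_k=\sum_{l\ge0}2^{l(1-7k/8)}\;2^{-7k/8}\sum_{j=1}^{k-1}\binom kj\mathcal Z_j\mathcal Z_{k-j}.
\]
The sum over $l$ is less than $3$. For $c_k=\mathcal Z_k/(k!)^{1/8}$ we obtain
\[
c_k\le3\sum_{j=1}^{k-1}\Big(2^{-k}\binom kj\Big)^{7/8}c_jc_{k-j}\le3\sum_{j=1}^{k-1}c_jc_{k-j}.
\]
Comparison with the Catalan numbers gives $c_k\le12^k$. By (\ref{box}), the integral in (\ref{ineq}) is at most $\mathcal Z_k^2$.
\end{proof}

\section{The spin field in radial quantization}\label{sec:field}

\subsection{Bosonization}

The square of the spin field is the cosine of a free field \cite{DSZ}. We need this as an identity between arbitrary matrix elements, and we derive it in that form.

Let $\mathcal M_d$, $d=0,\frac12,\frac1{16}$, be the irreducible unitary Virasoro modules of central charge $\frac12$. Put
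\[
\HH_d=\mathcal M_d\otimes\mathcal M_d,\qquad \HH_{\rm e}=\HH_0\oplus\HH_{1/2},\qquad
\HH_{\rm o}=\HH_{1/16},\qquad \HH=\HH_{\rm e}\oplus\HH_{\rm o}.
\]
Let $v_d\in\HH_d$ be the normalized highest weight vectors, and $\Om=v_0$. Let $D$ and $J$ be the sum and the difference of the two operators $L_0$. The spectrum of $D$ lies in $\mathbb Z_{\ge0}$ on the even part $\HH_{\rm e}$, and in $\frac18+\mathbb Z_{\ge0}$ on the odd part $\HH_{\rm o}$. The operator $J$ has integer spectrum, and $\operatorname{tr}e^{-tD}<\infty$ for $t>0$.

On $\FF$, let $L_n=\frac12\sum_j{:}a_ja_{n-j}{:}$, and define $X_n$ by $V_2(\zeta)+V_{-2}(\zeta)=\sum X_n\zeta^{-n-2}$. We use the following result of \cite{DMZ}; see also \cite[Section 3]{DGH}. The operators $L^\pm_n=\frac12L_n\pm\frac14X_n$ form two commuting unitary Virasoro algebras of central charge $\frac12$. Let $\FF_c$ be the subspace of charges $p\in c+2\mathbb Z$, and write $[d,d']=\mathcal M_d\otimes\mathcal M_{d'}$. Then
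\be\label{dec}
\FF_0=[0,0]\oplus[\tfrac12,\tfrac12],\qquad \FF_1=[\tfrac12,0]\oplus[0,\tfrac12],\qquad
\FF_{\pm1/2}=[\tfrac1{16},\tfrac1{16}].
\ee
The highest weight vectors are, in this order, $|0\ra$, $a_{-1}|0\ra$, $(|1\ra\pm|{-1}\ra)/\sqrt2$ and $|{\pm\frac12}\ra$.

Let $\KK=\bigoplus_c\FF_c\otimes\FF_c$, with $c\in\{0,1,\pm\frac12\}$. Denote the two charges by $p,p'$. Let $\iota$ now reverse all oscillators and charges; it commutes with the $L_n^\pm$. By (\ref{dec}), the $\iota$-invariant part of $\KK$ is
\[
\KK^+=(\HH_{\rm e}\otimes\HH_{\rm e})\oplus(\HH_{\rm o}\otimes\HH_{\rm o}).
\]
Here the two copies of $L^+$ act on the first factor and those of $L^-$ on the second. On finite vectors of $\KK$ define the Hermitian form
\[
\Theta=2^{-1/2}(-1)^{(p-p')/2}\sum_{q=\pm1/2}V_q(1)\otimes V_q(1).
\]
It commutes with $\iota$ and with $p-p'$.

\begin{lemma}\label{lem:bos}
There is a Hermitian form $\si$ on the finite vectors of $\HH$ which exchanges $\HH_{\rm e}$ and $\HH_{\rm o}$ and satisfies
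\be\label{prim}
[L_n-L_0,\si]=\tfrac n{16}\,\si
\ee
for both Virasoro algebras, with $\la v_{1/16},\si v_0\ra=1$ and $\la v_{1/16},\si v_{1/2}\ra=\frac12$. Moreover, $\si\otimes\si=\Theta$ on $\KK^+$.
\end{lemma}

\begin{proof}
For $q=\pm\frac12$ we have $[L_n-L_0,V_q(1)]=\frac n8V_q(1)$. By (\ref{wick}), the \emph{anti}commutator of $X_n$ and $V_q(1)$ equals $V_{-3q}(1)$, whatever $n$. The sign in $\Theta$ anticommutes with $X_n$ acting on either factor. So $[X_n-X_0,\Theta]=0$, and $\Theta$ satisfies (\ref{prim}) for each of the four Virasoro algebras on $\KK$.

The vector $v_{1/16}\otimes v_{1/16}$ is $(|\frac12,\frac12\ra+|{-\frac12},-\frac12\ra)/\sqrt2$. The remaining highest weight vectors are the tensor squares of the first four vectors listed after (\ref{dec}). Using $\la q|V_q(1)a_{-1}|0\ra=-q$, we find that $\la v_{1/16}\otimes v_{1/16},\Theta\,v_d\otimes v_{d'}\ra$ equals $1,\frac12,\frac12,\frac14$ for $(d,d')=(0,0),(\frac12,0),(0,\frac12),(\frac12,\frac12)$.

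For $\xi\in\HH_{\rm o}$ and $\eta\in\HH_{\rm e}$, set $\la\xi,\si\eta\ra=\la\xi\otimes v_{1/16},\Theta\,\eta\otimes v_0\ra$, and extend by Hermitian symmetry. This form has the stated properties. A form satisfying (\ref{prim}) between highest weight modules is determined by its value on the highest weight vectors, by induction on the level. These values agree for $\si\otimes\si$ and $\Theta$.
\end{proof}

The spin field is defined by
\[
\si[\tau,\theta]=e^{\tau D+i\theta J}\,\si\,e^{-\tau D-i\theta J},\qquad
\si(e^{\tau+i\theta})=e^{-\tau/8}\si[\tau,\theta]\quad(\tau\in\mathbb R).
\]
Note that $\si(w)^*=|w|^{-1/4}\si(1/\bar w)$.

Apply Lemma \ref{lem:bos} and Proposition \ref{prop:ineq} with $k=1$ to joint eigenvectors of $D$ and $J$. For these, $\gamma_\mu$ is constant. It follows that the matrix elements of $\si$ in a joint eigenbasis are uniformly bounded. Hence $e^{-tD}\si e^{-tD}$ is a bounded operator for $t>0$.

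\subsection{Estimates for matrix elements}

For finite $\xi,\eta\in\HH$ and $\Re\tau_1<\dots<\Re\tau_k$, the function
\[
W(\tau,\theta)=\la\xi,\si[\tau_k,\theta_k]\cdots\si[\tau_1,\theta_1]\,\eta\ra
\]
is therefore well defined and holomorphic in $\tau$. If $D\xi=E\xi$ and $D\eta=E'\eta$, then $W=e^{E\tau_k-E'\tau_1}W_0$, where $W_0$ is a power series in the variables $y_j=e^{-(\tau_{j+1}-\tau_j)/8}$, $|y_j|<1$. Put
\[
\zeta_j=e^{\tau_j+i\theta_j},\qquad \zeta'_j=e^{\tau_j-i\theta_j}.
\]

\begin{lemma}\label{lem:W}
\begin{itemize}
\item[(a)] $W$ extends continuously to $\Re\tau_1\le\dots\le\Re\tau_k$, away from the points where $\zeta_i=\zeta_j$ or $\zeta_i'=\zeta_j'$ for some $i\neq j$. For eigenvectors $\xi,\eta$ of $D$, the integral $\int_{[0,2\pi]^k}|W_0|^2d\theta$ is bounded on this closed region of $\tau$. The same is true if some of the angles are frozen instead of integrated, provided $|1-\zeta_i/\zeta_j|$ and $|1-\zeta'_i/\zeta'_j|$ stay bounded below for frozen $i<j$.
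\item[(b)] If all $\tau_j$ are imaginary, then $|W|^2\le B(\zeta,\zeta')$, where $B$ is symmetric under permutations of the pairs $(\zeta_j,\zeta'_j)$ and
\[
\int_{\mathbb T^{2k}}B\,dm\le C^k(k!)^{1/4}\|\xi\|^2\|\eta\|^2
\]
with an absolute constant $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\xi$ and $\eta$ have definite parity. By Lemma \ref{lem:bos}, $W^2$ is the corresponding matrix element of a product of $k$ fields $\Theta$ between $\xi\otimes\xi$ and $\eta\otimes\eta$. We evaluate it by (\ref{wick}).

(a) For eigenvectors of $D$ we obtain
\be\label{square}
W_0^2=2^{-k/2}\sum_{\mu\in\{\pm1\}^k}p_\mu\prod_{i<j}\big[(1-\zeta_i/\zeta_j)(1-\zeta'_i/\zeta'_j)\big]^{\mu_i\mu_j/4}.
\ee
Here $p_\mu$ is a Laurent polynomial in the $y_j$ and $e^{i\theta_j}$. It contains no negative powers of $y_j$, since energies are nonnegative. So $p_\mu$ is bounded for $|y_j|\le1$.

The right side of (\ref{square}) is continuous up to the boundary points in question. At such a point either it vanishes, or $W_0$ coincides nearby with one branch of its square root. This gives the continuous extension.

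For the bound we use a standard cancellation of dipoles (cf.\ \cite{HS}). The quantity $d_{ij}=|1-\zeta_i/\zeta_j|$, $i<j$, is comparable to the distance between $\ln\zeta_i$ and $\ln\zeta_j$ on the cylinder $\mathbb C/2\pi i\mathbb Z$, truncated at $1$. Choose a closest pair of opposite charges. By the triangle inequality, the two factors of $\prod d_{ij}^{\mu_i\mu_j}$ which link this pair to any third point have a bounded product. Remove the pair and repeat. We obtain
\[
\prod_{i<j}d_{ij}^{\mu_i\mu_j}\le C_k\sum_{\pi}\prod_{\{i,j\}\in\pi}d_{ij}^{-1},
\]
where $\pi$ runs over families of disjoint pairs. The same holds for $\zeta'$. Thus $|W_0|^2$ is bounded by a constant times a sum of products $\prod_\pi d_{ij}^{-1/2}$, in $\zeta$ or in $\zeta'$. Each factor is integrable in either of its angles, uniformly in all other variables. This proves (a).

(b) Decompose $\xi\otimes\xi$ and $\eta\otimes\eta$ according to the charges $p,p'$. For imaginary $\tau_j$, all powers of $\zeta_j,\zeta_j'$ in (\ref{wick}) have modulus one. Hence
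\[
|W|^2\le2^{-k/2}\sum_\mu\sum_{p,p'}\gamma_\mu^{p,p'}(\zeta,\zeta').
\]
Here $\gamma_\mu^{p,p'}$ is the function of Proposition \ref{prop:ineq} formed with the component $(p,p')$ of $\eta\otimes\eta$ and the component $(p+q,p'+q)$ of $\xi\otimes\xi$, where $q=\frac12\sum\mu_j$. The right side is symmetric, because of the sum over $\mu$. Now use (\ref{ineq}) and the Cauchy--Schwarz inequality in $p,p'$. General $\xi,\eta$ are split into even and odd parts.
\end{proof}

For $\xi=\eta=\Om$, the same calculation gives
\be\label{crit}
\la\Om,\si(z_1)\cdots\si(z_n)\Om\ra=\la\si(z_1)\cdots\si(z_n)\ra_0:=
\Big(2^{-n/2}\sum_{\substack{\mu\in\{\pm1\}^n\\ \sum\mu_j=0}}\prod_{i<j}|z_i-z_j|^{\mu_i\mu_j/2}\Big)^{1/2}.
\ee
Both sides vanish for odd $n$. For even $n$ the positive root is the correct one. Indeed, the radially ordered region is connected, and when the moduli are widely separated the leading term passes alternately through $\Om$ and $v_{1/16}$, with coefficient $1$.

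For points of distinct moduli in the punctured unit disc, let $\varphi(z)=\si(z_1)\cdots\si(z_n)\Om\in\HH$, ordered by modulus. By (\ref{crit}),
\be\label{gram}
\la\varphi(z'),\varphi(z)\ra=\prod_j|z'_j|^{-1/4}\,\Big\la\prod_j\si(1/\bar z'_j)\prod_i\si(z_i)\Big\ra_0 .
\ee
Hence $\varphi$ extends continuously to all configurations of distinct points of the punctured disc.

\section{Analysis of the transfer operator}\label{sec:U}

\subsection{Boundedness}

For $\Re\tau\ge0$, let $U_0(\tau)=e^{-\tau D}$. For $k\ge1$ and finite $\xi,\eta$, define
\be\label{Uk}
\la\xi,U_k(\tau)\eta\ra=\int e^{\lb(\tau_1+\dots+\tau_k)}
\la\xi,e^{-\tau D}\si[\tau_k,\theta_k]\cdots\si[\tau_1,\theta_1]\eta\ra\,d\theta\,d\tau_1\cdots d\tau_k .
\ee
The $\tau_j$ run along the segment from $0$ to $\tau$ in the order $\tau_1,\dots,\tau_k$, and $\theta\in[0,2\pi]^k$. For real $\tau$ this is the coefficient of $h^k$ in (\ref{defU}).

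\begin{proposition}\label{prop:Uk}
There is an absolute constant $C$ such that
\be\label{Ukbound}
\|U_k(\tau)\|\le\big(C|1+\tau|e^{\lb\Re\tau}\big)^k(k!)^{-7/8},\qquad\Re\tau\ge0 .
\ee
\end{proposition}

\begin{proof}
Fix finite unit vectors $\xi,\eta$, and let
\[
f(\tau)=(1+\tau)^{-k}e^{-k\lb\tau}\la\xi,U_k(\tau)\eta\ra .
\]
Lemma \ref{lem:W}(a) gives uniform integrability. So $f$ is holomorphic for $\Re\tau>0$, and continuous and bounded for $\Re\tau\ge0$. This bound depends on $\xi$ and $\eta$.

Let $\tau=it$, $t\in\mathbb R$. Apply Lemma \ref{lem:W}(b) to $e^{itD}\xi$ and $\eta$. Since $B$ is symmetric, the integral of $B^{1/2}$ over ordered times is $1/k!$ times the integral over all times. The map $(t_j,\theta_j)\mapsto(e^{i(t_j+\theta_j)},e^{i(t_j-\theta_j)})$ preserves Haar measure on the two-dimensional torus. Covering the time interval by periods, we get
\[
|\la\xi,U_k(it)\eta\ra|\le\frac{(2\pi)^k(2\pi+|t|)^k}{k!}\Big(\int B\,dm\Big)^{1/2}
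\le C^k|1+it|^k(k!)^{-7/8}.
\]
By the Phragm\'en--Lindel\"of principle, $|f|\le C^k(k!)^{-7/8}$ in the whole half-plane. This constant no longer depends on $\xi$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}(i)]
By (\ref{Ukbound}), the series $U(\tau;h)=\sum h^kU_k(\tau)$ converges in norm, locally uniformly. This gives all statements except (\ref{comp}).

Let $\tau,\tau'>0$. In the integral for $\la\xi,U_k(\tau+\tau')\eta\ra$, take the part where exactly $j$ of the times are less than $\tau$. Insert $e^{-\epsilon D}$, $\Re\epsilon>0$, at time $\tau$. By Lemma \ref{lem:W}(a), the result is a bounded holomorphic function of $y=e^{-\epsilon/8}$ in the unit disc, continuous at $y=1$. By Cauchy's formula and Fubini's theorem, its coefficient of $y^{8E}$ is
\[
e^{(k-j)\lb\tau}\la\xi,U_{k-j}(\tau')\Pi_EU_j(\tau)\eta\ra .
\]
Sum over $E$ and let $\epsilon\to0$. We obtain $U_k(\tau+\tau')=\sum_je^{(k-j)\lb\tau}U_{k-j}(\tau')U_j(\tau)$, which is (\ref{comp}) for positive $\tau,\tau'$. The identity extends to the open half-planes by analyticity. It extends to their boundaries by weak continuity, one variable at a time.
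\end{proof}

\subsection{The normal form}

\begin{proof}[Proof of Theorem \ref{thm:U}(ii)]
We remove the logarithm of the monodromy and then average over a period, as in Bochner's linearization of a compact group action. Let $\omega=16\pi$ and $h_t=he^{i\lb t}$. Then $e^{-i\omega D}=1$ and $h_\omega=h$. Define the monodromy operator
\[
M(h)=U(i\omega;h).
\]
By (\ref{Ukbound}), $\|M(h)-1\|\le C|h|$ for small $h$. So $\Lambda(h)=(i\omega)^{-1}\ln M(h)$ is defined by the power series of the logarithm, and $\Lambda(0)=0$.

Applying (\ref{comp}) to $it+i\omega$ in both orders gives $U(it;h)M(h)=M(h_t)U(it;h)$. The same relation therefore holds with $\Lambda$ in place of $M$. It follows that $K(t;h)=U(it;h)e^{-it\Lambda(h)}$ satisfies
\be\label{cocycle}
K(t+t';h)=K(t';h_t)K(t;h),\qquad K(\omega;h)=1,\qquad K(t;h)\Lambda(h)=\Lambda(h_t)K(t;h).
\ee
In particular $K$ is $\omega$-periodic in $t$. Set
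\[
A(h)=\frac1\omega\int_0^\omega e^{it'D}K(t';h)\,dt',
\]
the integral being weak. Then $A$ is holomorphic and $A(0)=1$, so $A(h)$ is invertible for small $h$. By (\ref{cocycle}), $A(h_t)K(t;h)=e^{-itD}A(h)$. Thus $S=A^{-1}$ satisfies
\be\label{KS}
K(t;h)=S(h_t)e^{-itD}S(h)^{-1}.
\ee

For a holomorphic operator function $Y(h)=\sum Y_kh^k$, define its resonant part by
\[
Y^\natural(h)=\frac1\omega\int_0^\omega e^{itD}Y(h_t)e^{-itD}dt .
\]
This operation keeps exactly the blocks $\Pi_{E-\lb k}Y_k\Pi_E$. We have $Y=Y^\natural$ if and only if $Y(h_t)e^{-itD}=e^{-itD}Y(h)$ for all $t$. Hence (\ref{KS}) remains true if $S$ is replaced by $S(S^\natural)^{-1}$. After this replacement, $S^\natural=1$.

Finally let $N=S^{-1}\Lambda S$. The last relation in (\ref{cocycle}), together with (\ref{KS}), gives $N=N^\natural$. This proves (\ref{reson}), and (\ref{normal}) for imaginary $\tau$, in some disc $|h|<h_0$. Both sides of (\ref{normal}) are holomorphic in the strip $\Re\tau>0$, $|he^{\lb\tau}|<h_0$, and weakly continuous up to the imaginary axis. They therefore agree in the strip.
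\end{proof}

By (\ref{reson}), we also have
\be\label{ND}
e^{-\tau D}N(h)=N(he^{\lb\tau})\,e^{-\tau D}
\ee
for the same values of $\tau$ and $h$.

\section{The scaling limit as a scalar product}\label{sec:limit}

\subsection{Lattice estimates}

We use the FKG, Griffiths and GHS inequalities, and the following known properties of the critical model.
\begin{itemize}
\item[(L1)] As $\delta\to0$, $\E_0[\si^\delta(z_1)\cdots\si^\delta(z_n)]$ tends to (\ref{crit}), locally uniformly for distinct points \cite{CHI,Dub}.
\item[(L2)] $\E_0[\si^\delta(w)\si^\delta(w')]\le C|w-w'|^{-1/4}$. In zero field, the mean of $\si^\delta$ at the center of a disc of radius $\rho$ with $+$ boundary conditions is at most $C\rho^{-1/8}$ \cite{DHN,CHI}.
\item[(L3)] In zero field, a correlation of $2n$ spins is at most the sum over pairings of the products of two-point functions \cite{New}. By (L1), this also holds for (\ref{crit}).
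\item[(L4)] If $L/\delta$ is large, the annulus $L<|w|<3L/2$ contains a circuit of $+$ spins around the origin with probability at least $c>0$. This holds for all boundary conditions on the annulus and all nonnegative fields.
\end{itemize}
Property (L4) is a standard consequence of the crossing estimates of \cite{DHN} for the FK representation, which are uniform in the boundary conditions. With probability bounded below, the annulus contains an open circuit between two dual circuits. Its cluster is colored $+$ with probability $\frac12$. A nonnegative field only increases the probability.

Let $f\ge0$ be bounded and compactly supported. By ``the field $f$'' we mean the extra weight $\exp\int f\si^\delta d^2w$. The constant field $h$ is thus the one in (\ref{defG}). Define
\[
Z[f;z]=\sum_{k\ge0}\frac1{k!}\int f(w_1)\cdots f(w_k)\,\la\si(w_1)\cdots\si(w_k)\si(z_1)\cdots\si(z_n)\ra_0\,d^2w,
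\]
and write $Z[f]$ if $n=0$. By (L1)--(L3) and dominated convergence,
\be\label{Zconv}
Z[f;z]=\lim_{\delta\to0}\E_0\Big[\si^\delta(z_1)\cdots\si^\delta(z_n)\exp\int f\si^\delta d^2w\Big],
\ee
locally uniformly in $z$. Indeed, the $k$-th term is at most $C^k/\sqrt{k!}$ for $k\ge1$, uniformly in $\delta$.

Next, consider a disc of radius $\rho$ around $w$, on which $0\le f\le b$. For any boundary conditions,
\be\label{onept}
|\E[\si^\delta(w)]|\le C(\rho,b).
\ee
By FKG it suffices to check this for $+$ boundary conditions. By GHS the mean is concave in the strength of the field. It is thus at most its zero-field value plus $b$ times the integral of the zero-field covariance. By GHS and Griffiths, this covariance is at most $\E_0[\si^\delta(w)\si^\delta(w')]$. Now (L2) gives (\ref{onept}).

Let $f_R=h\mathbf 1_{|w|<R}$.

\begin{proposition}\label{prop:G}
The limit (\ref{defG}) exists, and
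\be\label{GR}
G_h(z)=\lim_{R\to\infty}Z[f_R;z]/Z[f_R].
\ee
\end{proposition}

\begin{proof}
We use a circuit argument of the kind used in \cite{CGN}. Let $\E_R$ and $\E_\infty$ be the lattice expectations with the fields $f_R$ and $h$. Let $O=\prod_j\si^\delta(z_j)$ and $L=1+\max|z_j|$. Griffiths' inequality gives $0\le\E_RO\le\E_\infty O$. By (\ref{onept}) and the Markov property for small disjoint discs around the $z_j$, the expectation of $O$ given the spins outside these discs is at most $C$ in absolute value.

By (L4), there is a $+$ circuit around the origin in $L<|w|<R-1$ with probability at least $1-\epsilon_R$. Here $\epsilon_R\to0$ as $R\to\infty$, uniformly for small $\delta$. Given the outermost such circuit, the expectation of $O$ is at least $\E_\infty O$, again by Griffiths' inequality. Hence $0\le\E_\infty O-\E_RO\le2C\epsilon_R$. It remains to use (\ref{Zconv}).
\end{proof}

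The functions $G_h$ are translation invariant, by (\ref{defG}) and the local uniformity of the convergence. By (\ref{GR}) and the homogeneity of (\ref{crit}),
\be\label{scal}
G_h(z)=\rho^{-n/8}G_{h\rho^\lb}(z/\rho),\qquad\rho>0,
\ee
which is (\ref{defF}).

\subsection{The inner and outer vectors}

For distinct $z_j$ in the punctured unit disc, define
\[
\Phi(z;h)=\sum_{k\ge0}\frac{h^k}{k!}\int_{|w_j|<1}\varphi(w_1,\dots,w_k,z_1,\dots,z_n)\,d^2w .
\]
(Related vectors appear in \cite{Dens}.) By (L3), the kernel (\ref{gram}) is bounded by a sum over pairings of products of factors $|w-w'|^{-1/4}$ and $|1-\bar w'w|^{-1/4}$. It is positive and integrable, so the $k$-th integral converges in norm, and its squared norm is at most $C(z)^{k+1}(k+n)!$. Thus $\Phi(z;h)$ is an entire function of $h$ with values in $\HH$. For $R\ge1$,
\be\label{glue}
U(\ln R;h)\,\Phi(z;h)=R^{-n/8}\Phi(z/R;hR^\lb).
\ee
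To see this, write the right side as $R^{-D}$ applied to the integrals over $|w_j|<R$, and cut these integrals at the unit circle. The argument is the one given for (\ref{comp}), with the angles of the $z_j$ frozen in Lemma \ref{lem:W}(a). All $z_j$ lie on the same side of the cut, so inserting $e^{-\epsilon D}$ does not change their ratios.

\begin{proposition}\label{prop:Psi}
For every $h>0$ there is a vector $\Psi_h\in\HH$ such that
\be\label{GPsi}
G_h(z)=\la\Psi_h,\Phi(z;h)\ra
\ee
for all $n\ge0$ and all distinct $z_1,\dots,z_n$ in the punctured unit disc.
\end{proposition}

\begin{proof}
Let $R>2$ and $\psi_R=U(\ln R;h)^*\Om$. By (\ref{glue}) and (\ref{crit}), $\la\psi_R,\Phi(z;h)\ra=Z[f_R;z]$. In view of (\ref{GR}), it is enough to prove that
\be\label{harnack}
\|\psi_R\|\le C\,Z[f_R]
\ee
with $C$ independent of $R$. Any weak limit point of $\psi_R/Z[f_R]$ can then be taken as $\Psi_h$.

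Take adjoints in (\ref{defU}) and change variables by $w\mapsto1/\bar w$. This gives
\[
\psi_R=\sum_{k\ge0}\frac{h^k}{k!}\int_{1/R<|w_j|<1}\prod_j|w_j|^{-15/4}\,\varphi(w)\,d^2w .
\]
By (\ref{gram}), $\|\psi_R\|^2=Z[f]$. Here $f=h$ for $1<|w|<R$, $f=h|w|^{-15/4}$ for $1/R<|w|<1$, and $f=0$ elsewhere. Split $f=f_{\rm in}+f_{\rm mid}+f_{\rm out}$ at the radii $\frac12$ and $2$.

On the lattice, Jensen's inequality shows that removing $f_{\rm mid}$ lowers the logarithm of the partition function by at most $\int f_{\rm mid}\E_f[\si^\delta]\,d^2w$. Since $f$ is bounded on $|w|>\frac14$ uniformly in $R$, (\ref{onept}) and (\ref{Zconv}) give
\[
Z[f]\le C\,Z[f_{\rm in}+f_{\rm out}].
\]

The variable $O=\exp\int f_{\rm out}\si^\delta d^2w$ is positive and increasing in the spins. By FKG, its expectation given the spins in the unit disc is largest when they are all $+$. Call this largest value $O_+$. By (L4), there is a $+$ circuit in $\frac65<|w|<\frac95$ with probability at least $c$. Given the innermost one, the expectation of $O$ is at least $O_+$, by the Markov property and FKG. So $\E_0O\ge cO_+$, and
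\[
Z[f_{\rm in}+f_{\rm out}]\le c^{-1}Z[f_{\rm in}]\,Z[f_{\rm out}].
\]
Finally, $Z[f_{\rm in}]=Z[f_{\rm out}]$ by the inversion covariance of (\ref{crit}), and $Z[f_{\rm out}]\le Z[f_R]$. This proves (\ref{harnack}).
\end{proof}

\section{Expansion of the correlation functions}\label{sec:final}

By (\ref{scal}), it suffices to consider configurations $rz$, $r>0$, with $z$ in the unit disc. In Theorem \ref{thm:main} a small translation makes all $z_j$ nonzero.

\subsection{Analytic continuation}

Let $g>0$ and $0<s<1$, and put $x=g^{8/15}s$. Use (\ref{GPsi}) for the configuration $sz$, and (\ref{glue}) with $R=1/s$. We obtain
\be\label{rep}
F_z(x)=s^{n/8}G_g(sz)=\big\la\Psi_g,\,U(-\ln s;gs^\lb)\,\Phi(z;gs^\lb)\big\ra .
\ee
By Theorem \ref{thm:U}(i), the right side is holomorphic in $\ln s$ for $\Re\ln s<0$. So $F_z(e^\tau)$ is holomorphic for $\Re\tau<\frac8{15}\ln g$. Since $g$ is arbitrary, this proves Theorem \ref{thm:main}(i).

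\subsection{The convergent series}

Now fix $g=h_0/2$, and set
\[
x_0=g^{8/15},\qquad Y=S(g)^*\Psi_g,\qquad \Xi(z;h)=S(h)^{-1}\Phi(z;h).
\]
Substituting (\ref{normal}) and (\ref{ND}) into (\ref{rep}) gives
\be\label{rep2}
F_z(x)=\big\la Y,\,s^{-N(g)}s^D\,\Xi(z;gs^\lb)\big\ra,\qquad s=x/x_0,\quad|s|<1 .
\ee
The spectrum of $8D$ consists of nonnegative integers, and $8\lb=15$. Hence $s^D\Xi(z;gs^\lb)$ is a holomorphic function of $s^{1/8}$ in the unit disc, with values in $\HH$:
\[
s^D\,\Xi(z;gs^\lb)=\sum_{j\ge0}s^{j/8}\,\Xi_j,\qquad
\Xi_j=\sum_{E+\lb k=j/8}g^k\,\Pi_E\,\Xi^{(k)}.
\]
Here $\Xi^{(k)}$ is the coefficient of $h^k$ in $\Xi(z;h)$. Since $N(g)$ is bounded, the double series
\be\label{double}
F_z(x)=\sum_{j,l\ge0}s^{j/8}\,\frac{(-\ln s)^l}{l!}\,\la Y,N(g)^l\,\Xi_j\ra
\ee
converges absolutely and locally uniformly. This remains true after expanding the powers of $\ln s=\ln x-\ln x_0$.

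The vector $\Xi_j$ has energy at most $j/8$. By (\ref{reson}), $N(g)$ lowers the energy by at least $15/8$. So the terms with $l>j/15$ vanish. This proves Theorem \ref{thm:main}(ii).

The terms of (\ref{double}) with $j\ge J$ add up to $O(s^{J/8-\|N(g)\|})$ as $s\searrow0$. Hence $F_z(x)\to P_0=\la Y,\Om\ra\la\Om,\varphi(z)\ra$. The case $n=0$, where $F_z=1$, shows that $\la Y,\Om\ra=1$. So $P_0$ is the critical correlation.

\subsection{Identification of the coefficients}

Let $R>1$ and let $h$ be small. By (\ref{defI}), (\ref{glue}) and (\ref{normal}),
\be\label{Igen}
\sum_kh^kI_{\nu,k}(z;R)=R^{\Delta_\nu-n/8}\la e_\nu,\Phi(z/R;hR^\lb)\ra
=R^{\Delta_\nu}\big\la e_\nu,S(hR^\lb)R^{-D}R^{N(h)}\,\Xi(z;h)\big\ra .
\ee
Expand $R^{-D}=\sum R^{-E}\Pi_E$. At each order in $h$ we obtain a convergent expansion in the functions $R^{j/8}\ln^lR$, with $j$ and $l$ bounded above. The block $S_i\Pi_E$ comes with the power $R^{\Delta_\nu+\lb i-E}$. By (\ref{reson}), the blocks with $i\ge1$ for which this exponent is zero do not contribute. The terms of (\ref{Igen}) which contain no power of $R$ are therefore $\la e_\nu,R^{N(h)}\Xi(z;h)\ra$.

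By scaling, $I_{\nu,k}(rz;R)=r^{\Delta_\nu+\lb k-n/8}I_{\nu,k}(z;R/r)$. Taking the constant term, we find
\be\label{Cgen}
\sum_kh^kC_{\nu,k}(rz)=r^{\Delta_\nu-n/8}\big\la e_\nu,\,r^{-N(hr^\lb)}\,\Xi(z;hr^\lb)\big\ra .
\ee

Now let $h>0$ be arbitrary, and define $\rho$ by $h\rho^\lb=g$. Suppose that $s=r/\rho<1$. Then $hr^\lb=gs^\lb$. By (\ref{ND}), the right side of (\ref{Cgen}) equals
\[
r^{-n/8}\rho^{\Delta_\nu}\la e_\nu,\Upsilon(g)\ra,\qquad
\Upsilon(g')=r^{-N(g')}s^D\,\Xi(z;g's^\lb).
\]
The function $\Upsilon$ is holomorphic for $|g'|<h_0$. Its Taylor series $\sum g^k\Upsilon_k$ at $g'=g$ therefore converges absolutely in norm, and
\[
h^kC_{\nu,k}(rz)=r^{-n/8}\rho^{\Delta_\nu}g^k\la e_\nu,\Upsilon_k\ra .
\]
On the other hand, (\ref{rep2}) reads $G_h(rz)=r^{-n/8}\la Y,\rho^{N(g)}\Upsilon(g)\ra$. Expanding in the basis $(e_\nu)$ gives
\[
G_h(rz)=\sum_{\nu,k}\rho^{-\Delta_\nu}\la Y,\rho^{N(g)}e_\nu\ra\;h^kC_{\nu,k}(rz).
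\]
This series converges absolutely, by the Cauchy--Schwarz inequality in $\nu$.

Since $N(g)$ lowers the energy, $\la Y,\rho^{N(g)}e_\nu\ra$ is a polynomial in $\ln\rho$. It equals $1$ for $\nu=0$. As $\rho=(g/h)^{8/15}$, we have proved (\ref{cpt}). By (\ref{reson}), multiplication by $N(g')$ preserves the sum of the energy and $\lb$ times the order in $g'$. So the terms with $\Delta_\nu+\lb k=j/8$ are exactly those which come from $\Xi_j$. This completes the proof of Theorem \ref{thm:cpt}.

It remains to check the last statement of Theorem \ref{thm:main}(iii). By (\ref{defI}), $C_{\nu,k}$ vanishes unless $e_\nu$ has the parity of $n+k$. Let $n$ be even. Then either $k$ is even and $\Delta_\nu\in\mathbb Z_{\ge0}$, or $k$ is odd and $\Delta_\nu\in\frac18+\mathbb Z_{\ge0}$. In both cases $\Delta_\nu+\lb k\in\mathbb Z_{\ge0}+\frac{15}4\mathbb Z_{\ge0}$. \qed

\end{document}
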